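\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{times}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MD}{\mathsf{D}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\jp}[1]{\langle#1\rangle}
\DeclareMathOperator{\spn}{span}
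\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Hypoellipticity in total variation]{Hypoellipticity in Total Variation for Infinite-Dimensional Systems with Additive Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study parabolic equations with polynomial nonlinearity driven by
finitely many Wiener processes. H\"ormander-type theorems for such
systems give densities for finite-dimensional projections of the
solution. We remove the projection. Under a quantitative bracket
condition, with an optimal range of exponents, the law of the whole
solution depends continuously on the initial data in total variation.
In a smaller range, which contains our examples, the dependence is
$C^\infty$. In particular, the 2D Navier--Stokes equation forced on
four suitable Fourier modes is strong Feller. Its transition
probabilities have positive densities with respect to the invariant
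measure, smooth in the initial data, and it mixes exponentially in
total variation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper asks whether a finite number of Wiener processes can
regularize all of the degrees of freedom of a nonlinear evolution
equation at once, and in finite time. To explain the question, we first
recall what happens in finite dimensions.

Let $P_t$ be the Markov semigroup of the equation
\begin{equation}\label{eq:intro}
  du=F(u)\,dt+\sum_{k=1}^d g_k\,dW_k(t)
\end{equation}
in $\R^n$. If the $g_k$ and their iterated Lie brackets with $F$ and
with one another span $\R^n$ at every point, then H\"ormander's theorem
gives $P_t(x,dy)=\rho_t(x,y)\,dy$ with $\rho_t$ smooth. One consequence
makes no reference to Lebesgue measure: $P_t\varphi$ is smooth for
every bounded measurable $\varphi$. In particular $P_t\varphi$ is
continuous, which is the strong Feller property. These statements still
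make sense when \eqref{eq:intro} is a stochastic PDE.

Bakhtin and Mattingly \cite{BM07}, extending work of Mattingly and
Pardoux \cite{MP06} on the Navier--Stokes equation, treated stochastic
PDEs with polynomial $F$ and $d<\infty$. They proved that, under a
bracket condition, finite-dimensional projections of $u(t)$ have smooth
densities. They also raised the problem of finding a reference measure
with respect to which the whole law has a density. Their theorem was
extended by Hairer and Mattingly \cite{HM11} and, to multiplicative
noise, by Gerasimovi\v{c}s and Hairer \cite{GH19}. The densities in
these works remain those of finite-dimensional projections.

For the whole law, Hairer and Mattingly \cite{HM06} pointed out that no
bracket criterion for the strong Feller property was available in
infinite dimensions. They introduced the asymptotic strong Feller
property as a substitute. It gives unique ergodicity of the 2D
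Navier--Stokes equation with four forced modes \cite{HM06}, and mixing
in Wasserstein distances \cite{HM08}, but it does not exclude that
transition probabilities are mutually singular. The strong Feller
property and convergence in total variation are known for nonlinear
equations with infinitely many forced modes \cite{FM95,EH01,GM05}. For
finite $d$ and linear equations, the strong Feller property amounts to
null controllability \cite[Theorem 7.2.1]{DPZ96}. Liu and Xiang
\cite{LX26a} recently used this for the one-dimensional heat equation.
Their nonlinear results \cite{LX26b} concern the asymptotic property.
We know of no earlier bracket criterion for the strong Feller property
of a nonlinear parabolic equation with $d<\infty$.

We prove such a criterion. Suppose, roughly, that the eigenvectors of
the linear part with eigenvalue at most $\lambda$ are produced by
brackets of length $\lambda^\gamma$, with coefficients at most
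$\exp(\lambda^\gamma)$. If $\gamma<1$, then $x\mapsto P_t(x,\cdot)$ is
continuous in total variation for every $t>0$. This is false for
$\gamma=1$. If $\gamma$ is below an explicit $\gamma_*>1/2$ and the
drift satisfies a one-sided polynomial bound, the map is $C^\infty$.
No moment bounds on the solution or its linearization are assumed. For
the 2D Navier--Stokes equation, the condition on the forced modes used
in \cite{HM06,BM07} gives every $\gamma>1/2$, and it is also necessary.
There the invariant measure is a reference measure of the kind sought
in \cite{BM07}.

The main estimate concerns the Malliavin matrix on the cone of vectors
with a definite component in the modes below $\lambda$. The argument of
\cite{BM07} loses a fixed power with each generation of brackets, so
its lower bound is doubly exponentially small in their length. We
obtain $\exp(-C\lambda^\gamma\log\lambda)$. To do so we expand the
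inverse of the linearized flow to high order on a short interval, and
treat all brackets at once with the Carbery--Wright inequality
\cite{CW01}. The resulting cost is small compared with the dissipation
rate $\lambda$. Infinitely many approximate integrations by parts can
therefore be performed in finite time.

Several ingredients come from earlier work. Stochastic Taylor
expansions were used to bound Malliavin matrices by Kusuoka and Stroock
\cite{KS85}. The Carbery--Wright inequality is applied block by block,
for another problem, in \cite{HNTX15}. The regularized control behind
the approximate integration by parts is that of \cite{HM06}. The
iteration over shrinking intervals follows the method of Lebeau and
Robbiano \cite{LR95}, and the Gevrey estimate goes back to Foias and
Temam \cite{FT89}.

Our setting is narrower than that of \cite{BM07} in that the forcing
must be of Gevrey class, and its deterministic part constant in time.
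The smoothness we prove is in the initial point $x$. We do not know
whether it persists for $\gamma_*\le\gamma<1$.

\vspace{1ex}
\noindent\textbf{Organization:} Sections \ref{sec:setting} and
\ref{sec:basic} contain the setting and the main theorems, and Section
\ref{sec:appl} the applications. Section \ref{sec:malliavin} collects
local estimates and the Malliavin calculus we need. The two estimates
behind the main theorems are stated in Section \ref{sec:general}. They
and the theorems are proved in Section \ref{sec:proofs}. Section
\ref{sec:sharp} shows that the range $\gamma<1$ is optimal. The last
two sections, which do not depend on the results of the others, treat
Wiener polynomials and the size of Lie brackets.

\section{General Setting}\label{sec:setting}

Let $\HH$ be a real separable Hilbert space with norm $|\cdot|$. Let
$A$ be a positive definite self-adjoint operator with compact
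resolvent, and let $S(t)=e^{-tA}$. We write $\Pi_\lambda$ for the
spectral projection of $A$ on $[0,\lambda]$, and assume that
$\rank\Pi_\lambda\le\lambda^{d_0}$ for some $d_0>0$ and all large
$\lambda$. Fix $\sigma\in(0,1)$. For $r\in[0,1]$, the Gevrey space
$\HH_r$ is the domain of $e^{rA^\sigma}$, with norm
$|v|_r=|e^{rA^\sigma}v|$.

We consider the equation
\begin{equation}\label{eq:spde}
  du=F(u)\,dt+\sum_{k=1}^d g_k\,dW_k(t),\qquad
  F(u)=-Au+N(u),\qquad u(0)=x\in\HH .
\end{equation}
Here $W$ is a standard Wiener process in $\R^d$ with filtration
$\Fc_t$. We write $GW=\sum_k g_kW_k$ and
$\|W\|_\tau=\sup_{t\le\tau}|W(t)|$.

\begin{assumption}\label{a:poly}
The $g_k$ belong to $\HH_1$. There are $m\ge1$ and $\alpha\in[0,1)$
such that $N(v)=\sum_{j=0}^mN_j(v,\dots,v)$, where $N_j$ is symmetric
and $j$-linear, and
\[
  |A^{-\alpha}N_j(v_1,\dots,v_j)|_r\le C|v_1|_r\cdots|v_j|_r
  \qquad\text{for all } r\in[0,1].
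\]
\end{assumption}

The term $N_0$ is a deterministic force. A solution is a continuous
$\HH$-valued function satisfying
\begin{equation}\label{eq:mild}
  u(t)=S(t)x+Z(t)+\int_0^tS(t-s)N(u(s))\,ds ,
\end{equation}
where $Z(t)=GW(t)-\int_0^tAS(t-s)GW(s)\,ds$. For every $x$ and every
continuous path $W$, the contraction principle gives a unique maximal
solution $u(t)=\Phi_t(x,W)$.

\begin{assumption}\label{a:global}
For each $x\in\HH$, the solution almost surely exists for all time.
\end{assumption}

We set $P_t\varphi(x)=\E\varphi(\Phi_t(x,W))$ and write $P_t(x,\cdot)$
for the transition probabilities. The total variation norm is
$\|\mu\|_\TV=\sup_{\|\varphi\|_\infty\le1}|\int\varphi\,d\mu|$. It is
enough to take $\varphi$ in $C_b^\infty$, the space of smooth functions
on $\HH$ that are bounded together with each of their derivatives.
Indeed, smooth cylindrical functions already determine the norm.
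Throughout, $D$ is the Fr\'echet derivative, and
\[
  \jp{x}=(1+|x|^2)^{1/2},\qquad \kappa=\frac{1-\alpha}{2m}.
\]

\section{Basic Results}\label{sec:basic}

For vector fields $Q$ and $V$, let $[Q,V]=(DQ)V-(DV)Q$, and let
$[Q,V_1,\dots,V_j]$ denote $[\dots[Q,V_1],\dots,V_j]$. Define
\[
  \Bc_n=\bigl\{[g_i,V_1,\dots,V_j]:\ 1\le i\le d,\ 0\le j\le n,\
  V_1,\dots,V_j\in\{F,g_1,\dots,g_d\}\bigr\}.
\]
These are continuous polynomials from $\HH_r$ to $\HH$ for every $r>0$
(see Section \ref{sec:brackets}).

\begin{definition}
Let $\gamma\in(0,1]$. We say that condition $\mathrm H(\gamma)$ holds
if, for all large $\lambda$, all $v$ with $|v|_{1/\lambda}\le\lambda$,
and all $\phi\in\HH$,
\[
  |\Pi_\lambda\phi|\le e^{\lambda^\gamma}
  \max_{Q\in\Bc_{\lambda^\gamma}}|\ip{\phi}{Q(v)}|+\lambda^{-1}|\phi| .
\]
\end{definition}

\subsection{Existence of densities}

\begin{theorem}\label{th:cont}
Suppose that Assumptions \ref{a:poly} and \ref{a:global} hold, and that
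$\mathrm H(\gamma)$ holds for some $\gamma<1$. Then, for every $T>0$,
the map $x\mapsto P_T(x,\cdot)$ is uniformly continuous in total
variation on bounded subsets of $\HH$. In particular, $P_T$ is strong
Feller. Moreover, there is a probability measure $\mu_T$ on $\HH$ such
that
\[
  P_T(x,dy)=\rho_T(x,y)\,\mu_T(dy)\qquad\text{for all }x\in\HH,
\]
and $x\mapsto\rho_T(x,\cdot)$ is continuous from $\HH$ to $L^1(\mu_T)$.
\end{theorem}

\subsection{Smoothness of densities}

For smoothness we limit the rate at which the norm can grow.

\begin{assumption}\label{a:onesided}
There is $m_1$ such that $\ip{F(v)}{v}\le C\jp{v}^{m_1}$ for all
$v\in\bigcup_{r>0}\HH_r$.
\end{assumption}

If $\alpha\le1/2$ this follows from Assumption \ref{a:poly}, since then
$\ip{N(v)}{v}\le|A^{1/2}v|^2+C\jp{v}^{2m}$. Set
\[
  m_*=\max\{3,\,m_1,\,1/\kappa\},\qquad
  \gamma_*=\frac{m_*}{2m_*-2}>\frac12 .
\]

\begin{theorem}\label{th:smooth}
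Suppose that Assumptions \ref{a:poly}--\ref{a:onesided} hold, and that
$\mathrm H(\gamma)$ holds for some $\gamma<\gamma_*$. Then, for every
$T>0$, the map $x\mapsto\rho_T(x,\cdot)$ is $C^\infty$ from $\HH$ to
$L^1(\mu_T)$. For each $k$ there is $C_k$ such that
\begin{equation}\label{eq:main}
  \|D^kP_t\varphi(x)\|\le
  C_k\exp\bigl(k\jp{x}^{m_*}+kt^{-m_*}\bigr)\|\varphi\|_\infty
\end{equation}
for all $t\in(0,1]$, all $x\in\HH$ and all bounded measurable
$\varphi$.
\end{theorem}

\section{Applications}\label{sec:appl}

In the examples, constant brackets suffice. They are the ones that span
the spaces $\mathcal G_n$ of \cite{BM07}.

\begin{lemma}\label{l:criterion}
Let $m\ge2$, and fix an orthonormal eigenbasis of $A$. Suppose that the
following holds for all large $\lambda$. Each basis vector with
eigenvalue at most $\lambda$ is a linear combination of vectors
obtained from the $g_i$ by at most $C\sqrt\lambda$ applications of the
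maps $v\mapsto N_m(v,g_{k_1},\dots,g_{k_{m-1}})$, and the moduli of the
coefficients have sum at most $\lambda^{C\sqrt\lambda}$. Then
$\mathrm H(\gamma)$ holds for every $\gamma>1/2$.
\end{lemma}

\begin{proof}
For a constant field $v$ we have
$[v,F,g_{k_1},\dots,g_{k_{m-1}}]=-m!\,N_m(v,g_{k_1},\dots,g_{k_{m-1}})$.
Hence $|\Pi_\lambda\phi|\le\lambda^{d_0/2+C\sqrt\lambda}\max|\ip{\phi}{Q}|$,
the maximum being over the constant fields $Q\in\Bc_{mC\sqrt\lambda}$.
\end{proof}

On the torus $\T^n=(\R/2\pi\Z)^n$ we write $e_k(z)=e^{ik\cdot z}$. We
compute with these complex functions and take real and imaginary parts
at the end. A function $g$ is called \emph{Gevrey} if
$|\hat g(k)|\le Ce^{-|k|^{s_0}}$ for some $s_0>0$. Trigonometric
polynomials are an example. Given finitely many Gevrey functions and
$A=c-\nu\Delta$ with $c\ge0$, we choose $\sigma\le1/2$ so small that
they lie in $\HH_1$. The weight $\exp(r(c+\nu|k|^2)^\sigma)$ is then
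submultiplicative in $k$. Thus a multilinear estimate that uses only
the moduli of Fourier coefficients extends from $r=0$ to all
$r\in[0,1]$.

\subsection{A Reaction-Diffusion Equation}

Let $\nu>0$, and let $\mathsf p$ be a real polynomial of odd degree
$m\ge3$ with leading coefficient $a_m<0$. Consider
\begin{equation}\label{eq:RD}
  du=\bigl(\nu\Delta u+\mathsf p(u)\bigr)dt+\sum_{k=1}^dg_k\,dW_k(t),
\end{equation}
with Gevrey $g_k$.

\begin{theorem}
The conclusions of Theorems \ref{th:cont} and \ref{th:smooth} hold for
\eqref{eq:RD} in each of the following cases.
\begin{enumerate}
\item $\HH=H^s(\T^n)$ with $n\ge1$ and $s>n/2$, and the span of the
$g_k$ contains $1$, $\cos z_i$ and $\sin z_i$ for $i=1,\dots,n$.
\item $\HH=H^1_0(0,\pi)$, identified with the odd functions in
$H^1(\T)$, $\mathsf p(u)=a_1u+a_3u^3$, and the span of the $g_k$
contains $\sin z$ and $\sin2z$.
\end{enumerate}
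\end{theorem}

\begin{proof}
Take $A=1-\nu\Delta$ and $N(u)=u+\mathsf p(u)$. The algebra property of
$\HH$ gives Assumption \ref{a:poly} with $\alpha=0$, and hence
Assumption \ref{a:onesided}. The maximum principle, applied to $u-GW$,
bounds $\|u\|_{L^\infty}$ on finite time intervals. The estimate
$|\mathsf p(u)|\le C(\|u\|_{L^\infty})(1+|u|)$ then gives Assumption
\ref{a:global}. Lemma \ref{l:criterion} applies in the first case
because $N_m(e_j,e_\ell,1,\dots,1)=a_me_{j+\ell}$. It applies in the
second because
\[
  4N_3(\sin kz,\sin z,\sin z)
  =a_3\bigl(2\sin kz-\sin(k+2)z-\sin(k-2)z\bigr).
\]
In both cases the mode $k$ is reached in $O(|k|)$ steps, and the
coefficients grow by a bounded factor at each step.
\end{proof}

\subsection{2D Navier--Stokes Equation}

Let $\HH$ be the space of mean-zero functions in $L^2(\T^2)$, and let
$\mathcal K$ be the Biot--Savart operator. The vorticity $u$ solves
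\begin{equation}\label{eq:NS}
  du=\bigl(\nu\Delta u-(\mathcal Ku)\cdot\nabla u+\bar f\,\bigr)dt
  +\sum_{k=1}^dg_k\,dW_k(t),
\end{equation}
where $\nu>0$ and the functions $\bar f,g_k\in\HH$ are Gevrey. It is
classical that \eqref{eq:NS} is globally well posed for every
continuous $W$, and that $\Phi_t(x,W)$ is jointly continuous. Let
$\Zc_0=-\Zc_0$ be a nonempty finite subset of $\Z^2\setminus\{0\}$, and
let $\HH(\Zc_0)$ be the span of $\cos(k\cdot z)$ and $\sin(k\cdot z)$
for $k\in\Zc_0$. The condition of \cite{HM06} is
\begin{equation}\label{eq:HM}
  \text{$\Zc_0$ generates the group $\Z^2$ and has two elements of
  different length.}
\end{equation}
An example is $\Zc_0=\{\pm(1,0),\pm(1,1)\}$, for which one can take
$d=4$.

\begin{theorem}\label{th:NS}
Suppose that \eqref{eq:HM} holds and that
$\HH(\Zc_0)\subset\spn\{g_1,\dots,g_d\}$.
\begin{enumerate}
\item The conclusions of Theorems \ref{th:cont} and \ref{th:smooth}
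hold for \eqref{eq:NS}.
\item For every $T>0$ one can take $\mu_T$ to be the unique invariant
measure $\mu$. Then $\rho_T(x,\cdot)>0$ $\mu$-almost everywhere, for
every $x$.
\item There are $C,c>0$ such that
$\|P_t(x,\cdot)-\mu\|_\TV\le C(1+|x|^2)e^{-ct}$ for all $x$ and $t$.
\end{enumerate}
Conversely, suppose that $\bar f=0$, that
$\spn\{g_1,\dots,g_d\}=\HH(\Zc_0)$, and that \eqref{eq:HM} fails. Then
$P_T$ is not strong Feller for any $T$.
\end{theorem}

We take $A=-\nu\Delta$. Up to a sign, the symmetrized nonlinearity is
\begin{equation}\label{eq:N2}
  N_2(e_j,e_\ell)=\tfrac12\,(j^\perp\!\cdot\ell)
  \bigl(|j|^{-2}-|\ell|^{-2}\bigr)e_{j+\ell}.
\end{equation}
Call a step $j\to j+\ell$ with $\ell\in\Zc_0$ \emph{admissible} if $j$
and $\ell$ are not parallel and $|j|\ne|\ell|$. The next lemma adds a
bound on the number of steps to the reachability result of \cite{HM06}.

\begin{lemma}\label{l:lattice}
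Under \eqref{eq:HM}, every $k\in\Z^2\setminus\{0\}$ can be reached from
$\Zc_0$ in at most $C|k|$ admissible steps.
\end{lemma}

\begin{proof}
Let $|j|>3\max_{\ell\in\Zc_0}|\ell|$ and $\ell\in\Zc_0$. If $j$ is not
parallel to $\ell$, the step $j\to j+\ell$ is admissible. Otherwise
choose $\ell'\in\Zc_0$ not parallel to $\ell$. Then the steps
$j\to j+\ell'\to j+\ell'+\ell\to j+\ell$ are admissible. The unit
vectors are sums of elements of $\Zc_0$. Hence, for large $R$, one can
pass from any point of $\Gamma=\{j:\max(|j_1|,|j_2|)\ge R\}$ to each of
its nearest neighbors in a bounded number of steps. So one can pass
between any $j,k\in\Gamma$ in $C(|j|+|k|)$ steps.

The set $\Zc_0$ is not contained in a line. If all non-parallel pairs
in it had equal lengths, then all its elements would have the same
length. So there are non-parallel $a,b\in\Zc_0$ with $|a|>|b|$, and we
may assume that $a\cdot b\ge0$. The steps $a\to a+b\to a+2b\to\cdots$
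are admissible and enter $\Gamma$. This proves the lemma for
$k\in\Gamma$.

It remains to show that the finitely many other $k\neq0$ are reachable.
If not, take an unreachable $k$ of maximal length. Choose
$\ell\in\Zc_0$ not parallel to $k$ with $k\cdot\ell\le0$. Then
$|k-\ell|>\max(|k|,|\ell|)$. Thus $k-\ell$ is reachable and the step
$k-\ell\to k$ is admissible, a contradiction.
\end{proof}

We also need irreducibility. The underlying controllability result is
due to Agrachev and Sarychev \cite{AS06}. We include the short scaling
argument (compare \cite{GHM18}) in order to cover the force $\bar f$
and the topology used here.

\begin{lemma}\label{l:irred}
Under the hypotheses of the first part of Theorem \ref{th:NS}, the
measure $P_T(x,\cdot)$ has full support for all $T>0$ and $x\in\HH$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of $v\in\HH$ with the following property.
For all $x\in\HH$, $c\in\R$ and $\eps>0$, there are $t<\eps$ and a path
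$W$ with $|\Phi_t(x,W)-x-cv|<\eps$. By concatenation of paths and
continuity, $\mathcal E$ is a closed subspace. Taking $W$ linear on a
very short interval shows that $g_k\in\mathcal E$.

Let $\xi\in\mathcal E$ be a trigonometric polynomial and let $x'$ be
smooth. For $t\le R^{-2}$ put $y(t)=x'+R\xi+tR^2N_2(\xi,\xi)$. As
$R\to\infty$, both $|\dot y-F(y)|$ and $\|\nabla y\|_{L^\infty}$ are
$O(R)$. The energy estimate for $u(t)=\Phi_t(x+R\xi,0)$ therefore gives
$\frac{d}{dt}|u-y|\le CR(1+|u-y|)$. Letting $R\to\infty$ and then
$x'\to x$, we obtain
\[
  \Phi_{R^{-2}}(x+R\xi,0)-R\xi\to x+N_2(\xi,\xi).
\]
The shifts by $\pm R\xi$ can be approximated, since $\xi\in\mathcal E$.
Take $\xi=\xi_1+c\xi_2/2$, where $\xi_1,\xi_2\in\mathcal E$ are
eigenfunctions of $A$. By \eqref{eq:N2},
$N_2(\xi,\xi)=cN_2(\xi_1,\xi_2)$. Thus
$N_2(\xi_1,\xi_2)\in\mathcal E$, and Lemma \ref{l:lattice} gives
$\mathcal E=\HH$.

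Given a nonempty open set $O$, choose $s\in(0,T)$ and a nonempty open
set $O'$ with $\Phi_t(O',0)\subset O$ for all $t\le s$. Keep $W$
constant until time $T-s$, steer into $O'$ in time less than $s$, and
keep $W$ constant afterwards. The resulting path has
$\Phi_T(x,W)\in O$. So do all nearby paths, and these have positive
Wiener measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:NS}]
(1) The Fourier coefficients of
$(\mathcal Kv_1)\cdot\nabla v_2=\operatorname{div}(v_2\mathcal Kv_1)$
are bounded by $C|k|(a*b)(k)$, where $a(j)=|\hat v_1(j)|/|j|$ and
$b=|\hat v_2|$. The inequalities of H\"older and Young give
$\|a\|_{\ell^{4/3}}\le C|v_1|$ and
$\|a*b\|_{\ell^4}\le C|v_1||v_2|$. Since $|k|^{-3/4}\in\ell^4$,
Assumption \ref{a:poly} holds with $\alpha=7/8$. Assumption
\ref{a:onesided} holds because $\ip{N_2(v,v)}{v}=0$.

For an admissible step, the coefficient in \eqref{eq:N2} has modulus at
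least $(2|j|^2|\ell|^2)^{-1}$. Along the path of Lemma \ref{l:lattice}
we have $|j|\le C|k|$. So $e_k$ is a combination of the kind required
in Lemma \ref{l:criterion}, with coefficients of total modulus at most
$(C|k|)^{C|k|}$. Hence $\mathrm H(\gamma)$ holds for every
$\gamma>1/2$.

(2) and (3). If $P_T(x,B)>0$, then the continuous function
$P_{T/2}(\cdot,B)$ is positive on a nonempty open set. By Lemma
\ref{l:irred}, $P_T(x',B)>0$ for all $x'$. So for fixed $T$ the
measures $P_T(x,\cdot)$ are equivalent to one another, and hence to any
invariant measure.

It\^o's formula gives $\E|u(t)|^2\le e^{-\nu t}|x|^2+C$. By Harris'
theorem, in the form stated in the introduction of \cite{HMS11}, this
bound implies (3) and the existence and uniqueness of $\mu$, provided
that
\[
  \sup_{|x|,|x'|\le R}\|P_1(x,\cdot)-P_1(x',\cdot)\|_\TV<2
  \qquad\text{for every }R .
\]
By Lemma \ref{l:local}(a) below, there are $\tau<1$ and a compact set
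$B$ such that $P_\tau(x,B)\ge1/2$ whenever $|x|\le R$. On $B\times B$,
the function $\|P_{1-\tau}(y,\cdot)-P_{1-\tau}(y',\cdot)\|_\TV$ is
continuous and less than $2$. It is thus at most $2-c$ for some $c>0$,
and the supremum above is at most $2-c/4$. This proves (3). Statement
(2) follows, since $L^1(\mu)$ is a closed subspace of the space of
measures.

For the converse we use the invariant subspaces found in \cite{HM06}.
If $\Zc_0$ generates a proper subgroup, let $\hat\HH$ be the closed
span of the modes in that subgroup. Otherwise all elements of $\Zc_0$
have the same length, and we let $\hat\HH=\HH(\Zc_0)$. By
\eqref{eq:N2}, $\hat\HH$ is a proper closed subspace that is invariant
under \eqref{eq:NS}. The component $v$ of $u$ orthogonal to $\hat\HH$
satisfies
\[
  |\dot v+Av|\le|N(u)-N(u-v)|\le C|A^{1/2}u|\,|A^{1/2}v| ,
\]
and $|A^{1/2}u|$ is locally bounded for $t>0$. For such an inequality,
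backward uniqueness \cite{BT73} shows that $v(T)=0$ implies $v\equiv0$.
Hence $P_T\one_{\hat\HH}=\one_{\hat\HH}$, which is not continuous.
\end{proof}

\section{Malliavin Calculus}\label{sec:malliavin}

We use Malliavin calculus only on short intervals and for bounded
paths, where all derivatives of the flow are bounded. The linearized
flow $J_{s,t}$ is defined by
\begin{equation}\label{eq:J}
  J_{s,t}=S(t-s)+\int_s^tS(t-r)DN(u(r))J_{s,r}\,dr ,
\end{equation}
and $K_{s,t}=J_{s,t}^*$ is its adjoint.

\begin{lemma}\label{l:local}
Under Assumption \ref{a:poly}, there are $\tau_0\in(0,1/2]$ and $C_0$
with the following properties. If $\tau\le\tau_0$,
$|x|<2\tau^{-\kappa}$ and $\|W\|_\tau<2$, then the solution exists on
$[0,\tau]$, and for $0\le s\le t\le\tau$:
\begin{itemize}
\item[(a)] $|u(t)|\le|x|+C_0$ and $|u(t)|_t\le C_0\tau^{-\kappa}$;
\item[(b)] $\|A^{-\alpha}DN(u(t))\|\le C_0\tau^{-(1-\alpha)/2}$ and
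$\|J_{s,t}-S(t-s)\|\le C_0(t-s)^{(1-\alpha)/2}\le1$;
\item[(c)] $\Phi_t$ is $C^\infty$ in $(x,W)$, for the supremum norm on
$W$, and each of its derivatives of positive order is bounded uniformly
in $t,\tau,x,W$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\le1/2$ we have
\[
  \|e^{tA^\sigma}S(t)\|\le C,\qquad
  \|A^\alpha e^{tA^\sigma}S(t)\|\le Ct^{-\alpha},\qquad
  |Z(t)|_t\le C\|W\|_t .
\]
Let $\mathcal N(u)(t)$ be the integral in \eqref{eq:mild}. It is a
polynomial on $C([0,\tau],\HH)$. On a ball of radius $C'\tau^{-\kappa}$,
$\mathcal N$ and all its derivatives are bounded by
$C\tau^{1-\alpha-\kappa m}=C\tau^{(1-\alpha)/2}$. If
$\sup_t|u(t)|_t\le C'\tau^{-\kappa}$, then Assumption \ref{a:poly} with
$r=s$ gives the same bound for $\sup_t|\mathcal N(u)(t)|_t$.

Choose $C'$ large and then $\tau_0$ small. The right side of
\eqref{eq:mild} is then a contraction of the closed set
$\{u:\sup_t|u(t)|_t\le C'\tau^{-\kappa}\}$ in $C([0,\tau],\HH)$, and
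(a) follows. The first bound in (b) follows from (a), and the second
from \eqref{eq:J}. Finally, $S(\cdot)x+Z$ is a bounded linear function
of $(x,W)$, so (c) follows from the implicit function theorem.
\end{proof}

Let $\MD$ be the Malliavin derivative. For $h\in L^2([0,\tau],\R^d)$,
the derivative $\MD_h$ is taken in the direction
$\int_0^\cdot h(s)\,ds$. On $\{\|W\|_\tau<2\}$ we define
\[
  \Ac h=\MD_h\Phi_\tau=\int_0^\tau J_{s,\tau}Gh(s)\,ds,\qquad
  \MM=\Ac\Ac^* .
\]
The operator $\MM$ is the Malliavin matrix, and
\begin{equation}\label{eq:M}
  \ip{\MM\phi}{\phi}=\sum_{i=1}^d\int_0^\tau\ip{K_{t,\tau}\phi}{g_i}^2\,dt .
\end{equation}
By Lemma \ref{l:local}(c), both $J_{0,\tau}$ and $\Ac$ are bounded and
Lipschitz functions of $W$ in operator norm, with uniform constants.

\begin{lemma}\label{l:ibp}
Let $\tau\le1$. Let $U$ and $h$ be bounded functions of $W$, Lipschitz
for $\|\cdot\|_\tau$, with values in $\R$ and $L^2([0,\tau],\R^d)$
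respectively. Then
\[
  |\E\,\MD_hU|\le C\bigl(\sup|h|+\Lip h\bigr)(\E U^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\E\,\MD_hU=\E[U\,\MD^*h]$, and the Skorokhod integral
satisfies $\E(\MD^*h)^2\le\E|h|^2+\E\|\MD h\|_{\rm HS}^2$
\cite[Section 1.3]{Nua06}. Let $\pi_nW$ be the dyadic piecewise linear
interpolation of $W$. The function $h_n=h\circ\pi_n$ is a Lipschitz
function of finitely many Gaussian variables, so it is differentiable
almost surely. If $\E'$ is the expectation over an independent copy
$W'$ of $W$, then
\[
  \|\MD h_n\|_{\rm HS}^2=\E'|Dh_n(W)W'|^2\le(\Lip h)^2\,\E\|W\|_\tau^2
  \le4d(\Lip h)^2 .
\]
Since $h_n\to h$ in $L^2$ and $\MD$ is closed, $h$ is Malliavin
differentiable with the same bound. The same argument applies to $U$.
\end{proof}

\section{General Results}\label{sec:general}

In this section we suppose that Assumption \ref{a:poly} holds, and that
$\mathrm H(\gamma)$ holds for some $\gamma<1$. For $\eta\in(0,1)$ let
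\[
  \mathcal U(\lambda,\eta)=\{\phi\in\HH:|\phi|=1,\
  |\Pi_\lambda\phi|\ge\eta\}.
\]
The first result is a version of the spectral estimate of \cite{BM07}
with an explicit threshold. It is uniform down to times of order
$1/\lambda$.

\begin{theorem}\label{th:malliavin}
For each integer $p\ge1$ and each $\eta\in(0,1)$, there are $C$ and
$\lambda_0$ such that
\[
  \PP\Bigl\{\|W\|_\tau<1,\
  \inf_{\phi\in\mathcal U(\lambda,\eta)}\ip{\MM\phi}{\phi}<\eps\Bigr\}
  \le\eps^p
\]
whenever $\lambda\ge\lambda_0$, $2/\lambda\le\tau\le\tau_0$,
$|x|\le\tau^{-\kappa}$ and $\eps\le\exp(-C\lambda^\gamma\log\lambda)$.
\end{theorem}

The second is an approximate integration by parts, whose cost is
$\exp(o(1/\tau))$. Let
\[
  \vartheta(W)=\min\{1,\max\{0,3-4\|W\|_\tau\}\},\qquad
  \chi_\tau=\vartheta^2 .
\]
By Doob's inequality, $\PP\{\chi_\tau\ne1\}\le16d\tau$.

\begin{proposition}\label{p:step}
Let $\gamma'>\gamma$, $k\ge1$ and $\eps>0$. For all small $\tau$, all
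$|x|\le\tau^{-\kappa}$ and all $f\in C_b^\infty$,
\[
  \bigl\|\E\bigl[\chi_\tau D_x^k\bigl(f(\Phi_\tau(x,W))\bigr)\bigr]\bigr\|
  \le\eps\,n_k+\exp(\tau^{-\gamma'})\sum_{j=0}^{k-1}n_j ,
\]
where $n_j^2=\E\bigl[\one_{\|W\|_\tau<1}\|D^jf(u(\tau))\|^2\bigr]$.
\end{proposition}

\section{Proof of General Results}\label{sec:proofs}

\subsection{The Malliavin matrix}

We use the following notation. A \emph{word} is a sequence
$w=(i,k_1,\dots,k_j)$ with $1\le i\le d$ and $0\le k_1,\dots,k_j\le d$.
Its length is $|w|=j$, and $wk$ is the word obtained by appending $k$.
There are at most $(d+1)^{\ell+1}$ words of length at most $\ell$. Put
$W_0(t)=t$. Define vector fields by $Q_i=g_i$ and
\begin{equation}\label{eq:Qw}
  Q_{wk}=[Q_w,g_k]\quad(1\le k\le d),\qquad
  Q_{w0}=[Q_w,F]+\frac12\sum_{k=1}^dQ_{wkk}.
\end{equation}
Each element of $\Bc_j$ is a linear combination of the $Q_w$ with
$|w|\le2j$, with coefficients of total modulus at most $(1+d)^j$. Lemma
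\ref{l:brackets} provides a constant $C_*$ such that, for large
$\lambda$ and $1\le n\le\lambda$,
\begin{equation}\label{eq:Qbound}
  |Q_w(v)|_{1/(2\lambda)}\le\lambda^{C_*n}
  \qquad\text{if }|w|\le n\text{ and }|v|_{1/\lambda}\le\lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:malliavin}]
The cone $\mathcal U(\lambda,\eta)$ grows with $\lambda$. It is
therefore enough to treat $\eps=\exp(-C\lambda^\gamma\log\lambda)$.

\smallskip\noindent\emph{Step 1: parameters.}
Fix $a=4(C_*+4p+5)$ and $a_1=a+3d_0/\sigma+6$, and an integer
$L\ge2a_1+1$. Put
\[
  \ell=\lceil2\lambda^\gamma\rceil,\quad n=L\ell,\quad
  \delta=\lambda^{-a},\quad q=\lceil\lambda^{3d_0/\sigma+2}\rceil,\quad
  B=\lambda^{C_*n},\quad \Pi=\Pi_{\lambda^{3/\sigma}} .
\]
Then $M=\rank\Pi\le\lambda^{3d_0/\sigma}$, and $n=o(\lambda)$ because
$\gamma<1$. All inequalities below hold for large $\lambda$. We work on
the interval $[s,\tau]$, where $s=\tau-\delta\ge1/\lambda$. It is
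divided by the points $t_j=s+j\delta/q$, $0\le j<q$.

Let $\zeta$ be the first time at which $|W|=1$. Lemma \ref{l:local}
applies to the path stopped at $\zeta$. For $t\in[s,\tau]$ with
$t<\zeta$, it gives
$|u(t)|_{1/\lambda}\le C_0\lambda^\kappa\le\lambda$. So both
\eqref{eq:Qbound} and $\mathrm H(\gamma)$ apply at $v=u(t)$.

\smallskip\noindent\emph{Step 2: an approximate inverse of the
linearized flow.}
Define $\Pi\HH$-valued processes on $[s,\tau]$ by $Y_w=0$ for $|w|=n$,
and by
\[
  Y_w(t)=\one_{\zeta>s}\,\Pi Q_w(u(s))
  +\sum_{k=0}^d\int_s^tY_{wk}\,dW_k\qquad\text{for }|w|<n .
\]
For $t<\zeta$ set
\[
  E_w(t)=Q_w(u(t))-J_{s,t}Y_w(t).
\]
These processes are adapted. We claim that
\begin{equation}\label{eq:error}
  \E\bigl[\one_{t<\zeta}|E_w(t)|^2\bigr]^{1/2}\le\lambda^{-(4p+4)n}
  \qquad\text{for }|w|\le\ell,\ t\in[s,\tau].
\end{equation}

Between times $s$ and $\tau\wedge\zeta$, the process $u$ is bounded in
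$\HH_{1/\lambda}$. Hence it is a continuous semimartingale in
$\HH_{1/(2\lambda)}$ and satisfies \eqref{eq:spde} there. It\^o's
formula and \eqref{eq:Qw} give
\[
  dQ_w(u)=DF(u)Q_w(u)\,dt+\sum_{k=0}^dQ_{wk}(u)\,dW_k .
\]
For $|w|<n$, the processes $J_{s,t}Y_w(t)$ satisfy the same system.
This follows from \eqref{eq:J} and the product rule, after testing
against an eigenvector of $A$. Subtracting and passing to the mild
form, we get
\[
  E_w(t)=S(t-s)E_w(s)+\int_s^tS(t-r)DN(u)E_w\,dr
  +\sum_{k=0}^d\int_s^tS(t-r)E_{wk}\,dW_k .
\]
By \eqref{eq:Qbound} and the choice of $\Pi$,
$|E_w(s)|=|(1-\Pi)Q_w(u(s))|\le e^{-\lambda^2/2}B$.

Let $\eps_j$ be the supremum of the left side of \eqref{eq:error} over
$|w|=j$ and $t\in[s,\tau]$. It is finite, and $\eps_n\le B$. Insert
$\one_{r<\zeta}$ in the integrands above. By Lemma \ref{l:local}(b),
the first integral has $L^2$ norm at most
$C\delta^{(1-\alpha)/2}\eps_j\le\eps_j/2$. The It\^o isometry then
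gives
\[
  \eps_j\le2e^{-\lambda^2/2}B+4\sqrt{d\delta}\,\eps_{j+1}\qquad(j<n).
\]
For $j\le\ell\le n/2$ this yields
$\eps_j\le4e^{-\lambda^2/2}B+(4\sqrt{d\delta})^{n/2}B$. By the choice
of $a$, we obtain \eqref{eq:error}.

By Chebyshev's inequality, there is an event of probability at most
\[
  2q(d+1)^{\ell+1}\lambda^{-(8p+2)n}\le\lambda^{-(8p+1)n}
\]
outside of which $\|W\|_\tau<1$ implies
\begin{equation}\label{eq:smallE}
  \max_{j<q}\max_{|w|\le\ell}|E_w(t_j)|\le\lambda^{-3n},\qquad
  \sum_{i=1}^d\int_s^\tau|E_i(t)|^2\,dt\le\lambda^{-6n}.
\end{equation}

\smallskip\noindent\emph{Step 3: the Wiener polynomials are not small.}
We apply Proposition \ref{p:wiener} to $Y$, conditionally on $\Fc_s$,
with $b=\lambda^{-\ell}$ and $B'=\lambda^{(C_*+4p+1)n}$. We have
$\delta/(32qn^3)\ge\lambda^{-a_1}$ and $c_0n\le\lambda$. So the number
$\theta$ in that proposition satisfies
\[
  \theta\ge\lambda^{-\ell-2a_1\ell-n}\ge\lambda^{-2n}.
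\]
The first term of \eqref{eq:badprob} is at most $\lambda^{-(8p+1)n}$.
So is the second, because $q\ge\lambda^2M$ while
$\log(1+8B'/\theta)=O(n\log\lambda)$. Thus, outside an event of
probability $2\lambda^{-(8p+1)n}$, every $\psi\in\Pi\HH$ with
$|\psi|\le2$ satisfies
\begin{equation}\label{eq:implication}
  \min_{j<q}\max_{|w|\le\ell}|\ip{\psi}{Y_w(t_j)}|\ge2b
  \ \Longrightarrow\
  \Bigl(\sum_{i=1}^d\int_s^\tau\ip{\psi}{Y_i(t)}^2dt\Bigr)^{1/2}
  \ge\tfrac12\lambda^{-2n}.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Suppose that $\|W\|_\tau<1$ and that \eqref{eq:smallE} and
\eqref{eq:implication} hold. Let $\phi\in\mathcal U(\lambda,\eta)$. For
$t\in[s,\tau]$, Lemma \ref{l:local}(b) gives $|K_{t,\tau}\phi|\le2$ and
\[
  |\Pi_\lambda K_{t,\tau}\phi|\ge
  e^{-\lambda\delta}\eta-C_0\delta^{(1-\alpha)/2}\ge\eta/2 .
\]
By $\mathrm H(\gamma)$ and the remark after \eqref{eq:Qw},
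\[
  \max_{|w|\le\ell}|\ip{K_{t,\tau}\phi}{Q_w(u(t))}|
  \ge\frac\eta4\bigl(e(1+d)\bigr)^{-\lambda^\gamma}\ge3b .
\]
Put $\psi=\Pi K_{s,\tau}\phi$. Since $K_{s,t}K_{t,\tau}=K_{s,\tau}$,
\begin{equation}\label{eq:transfer}
  \ip{K_{t,\tau}\phi}{Q_w(u(t))}
  =\ip{\psi}{Y_w(t)}+\ip{K_{t,\tau}\phi}{E_w(t)} .
\end{equation}
By \eqref{eq:smallE}, the vector $\psi$ satisfies the premise of
\eqref{eq:implication}. Now use \eqref{eq:transfer} for the words of
length zero, together with \eqref{eq:M}, \eqref{eq:smallE} and
\eqref{eq:implication}. This gives
\[
  \ip{\MM\phi}{\phi}^{1/2}\ge\tfrac12\lambda^{-2n}-2\lambda^{-3n}
  \ge\lambda^{-3n}.
\]
The excluded events do not depend on $\phi$, and their total
probability is at most $\lambda^{-8pn}$. Since
$2L\lambda^\gamma\le n\le\frac83L\lambda^\gamma$, the theorem holds
with $C=16L$.
\end{proof}

\subsection{Integration by parts}

\begin{proof}[Proof of Proposition \ref{p:step}]
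Fix $\eta\in(0,1)$ with $2^{k+1}\eta\le\eps$. Let
$\lambda=\tau^{-1}\log(1/\tau)$, and let
$\eps_\lambda=\exp(-C\lambda^\gamma\log\lambda)$ be the threshold of
Theorem \ref{th:malliavin} for $p=1$. On $\{\|W\|_\tau<1\}$ put
\[
  J=J_{0,\tau},\qquad\beta=\eta^2\eps_\lambda,\qquad
  \Rc=\beta(\MM+\beta)^{-1}.
\]
If $\phi=\Rc\xi$ with $|\xi|\le1$, then $|\phi|\le1$ and
$\ip{\MM\phi}{\phi}\le\beta$. Outside the event of Theorem
\ref{th:malliavin}, this forces $|\Pi_\lambda\phi|\le\eta$. There we
have $\|\Rc\Pi_\lambda\|=\|\Pi_\lambda\Rc\|\le\eta$. Hence, for small
$\tau$,
\[
  \|\Rc J\|\le2\eta+\|(1-\Pi_\lambda)J\|
  \le2\eta+e^{-\lambda\tau}+C_0\tau^{(1-\alpha)/2}\le3\eta .
\]
On the exceptional event we still have $\|\Rc J\|\le2$. So for small
$\tau$,
\begin{equation}\label{eq:residual}
  \E\bigl[\one_{\|W\|_\tau<1}\|\Rc J\|^2\bigr]\le16\eta^2 .
\end{equation}

Let $\xi_1,\dots,\xi_k$ be unit vectors, and write $u=u(\tau)$. Define
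\[
  h=\Ac^*(\MM+\beta)^{-1}J\xi_1,\qquad
  U=D^{k-1}f(u)(J\xi_2,\dots,J\xi_k),
\]
with $U=f(u)$ if $k=1$. Then $J\xi_1=\Ac h+\Rc J\xi_1$. By the
resolvent identity, $\sup|h|+\Lip h\le C\beta^{-2}$ on the ball
$\{\|W\|_\tau<1\}$. The chain rule and Lemma \ref{l:local}(c) give
\[
  D_x^k(f\circ\Phi_\tau)(\xi_1,\dots,\xi_k)
  =\MD_hU+D^kf(u)(\Rc J\xi_1,J\xi_2,\dots,J\xi_k)+X ,
\]
where $|X|\le C\beta^{-2}\sum_{j<k}\|D^jf(u)\|$.

Multiply by $\chi_\tau$ and take expectations. By \eqref{eq:residual},
the middle term contributes at most
$2^{k-1}\cdot4\eta\,n_k\le\eps n_k$. For the first term, write
\[
  \chi_\tau\MD_hU=\MD_{\vartheta h}(\vartheta U)
  -\vartheta U\,\MD_h\vartheta .
\]
The functions $\vartheta h$ and $\vartheta U$, extended by zero, are
bounded and Lipschitz, and $|\MD_h\vartheta|\le4|h|$. By Lemma
\ref{l:ibp}, the first term contributes at most $C\beta^{-2}n_{k-1}$.
Finally, $C\beta^{-2}\le\exp(\tau^{-\gamma'})$ for small $\tau$, since
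$\gamma'>\gamma$.
\end{proof}

\subsection{Absolute continuity}

\begin{proof}[Proof of Theorem \ref{th:cont}]
Fix $R>0$ and $\gamma'\in(\gamma,1)$, and choose $c>1$ with
$c\gamma'<1$. For a large integer $j_0$ let
\[
  \tau_j=(j+j_0)^{-c},\qquad t_n=\sum_{j=1}^n\tau_j,\qquad
  t_\infty=\lim_n t_n .
\]
Then $t_\infty\to0$ as $j_0\to\infty$. Let
$\vartheta_0\in C_b^\infty$ take values in $[0,1]$, be equal to $1$ for
$|x|\le R+C_0$, and vanish for $|x|\ge R+C_0+1$. Define
\[
  \Qc_jf(x)=\vartheta_0(x)\,
  \E\bigl[\chi_{\tau_j}f(\Phi_{\tau_j}(x,W))\bigr].
\]
For large $j_0$, these operators preserve $C_b^\infty$ and do not
increase the supremum norm. Proposition \ref{p:step} with $k=1$ gives
\[
  \|D\Qc_jf\|_\infty\le\tfrac12\|Df\|_\infty
  +\bigl(C+\exp(\tau_j^{-\gamma'})\bigr)\|f\|_\infty .
\]
Let $\varphi\in C_b^\infty$ with $\|\varphi\|_\infty\le1$. Iterating,
we obtain
\[
  \|D\Qc_1\cdots\Qc_n\varphi\|_\infty\le C'+2^{-n}\|D\varphi\|_\infty,
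  \qquad
  C'=\sum_{j\ge1}2^{1-j}\bigl(C+e^{(j+j_0)^{c\gamma'}}\bigr).
\]
The series converges because $c\gamma'<1$.

By the Markov property, $\Qc_1\cdots\Qc_n\varphi(x)$ is the expectation
of $\varphi(u(t_n))$ times a product of cutoffs. Let $|x|\le R$. By
Lemma \ref{l:local}(a), all the factors $\vartheta_0$ equal $1$ on
$\{\|W\|_{t_\infty}\le1\}$. Hence
\[
  |P_{t_n}\varphi(x)-\Qc_1\cdots\Qc_n\varphi(x)|
  \le4dt_\infty+\sum_j16d\tau_j=20dt_\infty .
\]
Let $n\to\infty$, using the continuity of the paths of $u$, and then
take the supremum over $\varphi$. For $|x|,|x'|\le R$ we find
\[
  \|P_{t_\infty}(x,\cdot)-P_{t_\infty}(x',\cdot)\|_\TV
  \le C'|x-x'|+40dt_\infty .
\]
Markov operators do not increase total variation, so the same bound
holds at every time $T\ge t_\infty$. Since $t_\infty$ is arbitrarily
small, uniform continuity follows.

Finally, let $\mu_T=\sum_{i\ge1}2^{-i}P_T(x_i,\cdot)$ for a dense
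sequence $x_i$. By continuity, each $P_T(x,\cdot)$ lies in the closed
subspace $L^1(\mu_T)$ of the space of measures.
\end{proof}

\subsection{Smoothness of the density}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
Fix $\gamma'\in(\gamma,\gamma_*)$, and set
\[
  V(t,x)=\jp{x}^{m_*}+t^{-m_*}.
\]

\smallskip\noindent\emph{Step 1: truncation.}
Replace $N(v)$ by $\vartheta_1(|v|^2/R^2)N(v)$, where $\vartheta_1$ is
smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Let
$\Phi^R$ and $P^R$ be the resulting flow and semigroup. After applying
$A^{-\alpha}$, the $j$th derivative of the new nonlinearity is bounded
by $C_jR^m$. We estimate the equations in variations in the norm
$\sup_te^{-\omega t}|\cdot|$, with $\omega$ a large multiple of
$R^{m/(1-\alpha)}=R^{1/(2\kappa)}$. This gives
\begin{equation}\label{eq:apriori}
  \|D_x^k\Phi_t^R\|\le C_k\exp\bigl(C_kR^{1/(2\kappa)}\bigr)
  \qquad(t\le1,\ k\ge1).
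\end{equation}
Fix $\varphi\in C_b^\infty$ with $\|\varphi\|_\infty\le1$. Put
$f_t=P_t^R\varphi$ and
\[
  \Theta_k=\sup_{0<t\le1,\ x\in\HH}e^{-kV(t,x)}\|D^kf_t(x)\| .
\]
Then $\Theta_0\le1$, and $\Theta_k<\infty$ by \eqref{eq:apriori}. We
show by induction that $\Theta_k\le C_k$ for all $R\ge R(\varphi,k)$,
with $C_k$ independent of $\varphi$ and $R$.

Let $k\ge1$. Since $m_*>1/(2\kappa)$, the bound \eqref{eq:apriori}
shows that for large $R$ the supremum over $|x|\ge R/2$ is at most $1$.
From now on let $|x|<R/2$. Put
\[
  \tau=\tau_*V(t,x)^{-1/\gamma_*},\qquad\bar\tau=\tau\wedge\zeta ,
\]
where $\zeta$ is again the first time at which $|W|=1$, and
$\tau_*\le\tau_0$ will be chosen below. As $m_*/\gamma_*=2m_*-2$, we
have
\begin{equation}\label{eq:tau}
  \tau\le\tfrac12\jp{x}^{-(2m_*-2)},\qquad
  \tau\le\tfrac12t^{m_*+1},\qquad |x|\le\tau^{-\kappa}.
\end{equation}
By Lemma \ref{l:local}(a), for large $R$ the flows $\Phi^R$ and $\Phi$
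agree up to time $\bar\tau$, for all initial data near $x$.

\smallskip\noindent\emph{Step 2: the weight changes little in one step.}
Up to time $\bar\tau$ we have $\jp{u}\le C\jp{x}$. By Lemma
\ref{l:local}(a), we may apply It\^o's formula to $\jp{u}^{m_*}$ at
positive times and let the initial time tend to zero. Assumption
\ref{a:onesided} and $m_1\le m_*$ bound the drift from above by
$C\jp{x}^{2m_*-2}$. The quadratic variation of the martingale part
grows at most at the same rate. By \eqref{eq:tau}, both contribute at
most $C$ over $[0,\bar\tau]$. The same is true of
$(t-\bar\tau)^{-m_*}-t^{-m_*}$. The exponential martingale bound gives
\[
  \E\exp\bigl(2jV(t-\bar\tau,u(\bar\tau))\bigr)\le C_j^2e^{2jV(t,x)},
\]
with $C_j$ independent of $\tau_*$, $R$, $t$ and $x$. Consequently,
\begin{equation}\label{eq:nbar}
  \bar n_j:=\bigl(\E\|D^jf_{t-\bar\tau}(u(\bar\tau))\|^2\bigr)^{1/2}
  \le C_j\Theta_je^{jV(t,x)} .
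\end{equation}

\smallskip\noindent\emph{Step 3: absorption.}
We now hold $\tau$ fixed, so that $\bar\tau$ depends only on $W$. By
the strong Markov property,
$f_t(y)=\E f_{t-\bar\tau}(\Phi_{\bar\tau}(y,W))$ for $y$ near $x$.
Differentiate $k$ times at $y=x$, and insert
$1=\chi_\tau+(1-\chi_\tau)$.

Where $\chi_\tau\ne0$ we have $\bar\tau=\tau$, so Proposition
\ref{p:step} applies to $f_{t-\tau}$. For the other part we use Lemma
\ref{l:local}(c) and the Cauchy--Schwarz inequality. For any $\eps>0$
and all small $\tau_*$, the result is
\[
  \|D^kf_t(x)\|\le(\eps+C\sqrt{\tau_*})\,\bar n_k
  +\bigl(C+\exp(\tau^{-\gamma'})\bigr)\sum_{j<k}\bar n_j .
\]
Choose $\eps$ and then $\tau_*$ so that
$(\eps+C\sqrt{\tau_*})C_k\le1/2$, with $C_k$ from \eqref{eq:nbar}.
Since $\gamma'<\gamma_*$, we have $\tau^{-\gamma'}\le V(t,x)+C$.
Multiplying by $e^{-kV(t,x)}$, we obtain
\[
  \Theta_k\le1+\tfrac12\Theta_k+C\sum_{j<k}\Theta_j .
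\]
As $\Theta_k$ is finite, this completes the induction.

\smallskip\noindent\emph{Step 4: removal of the truncation.}
Let $\Delta_\xi$ denote the difference operator with increment $\xi$.
The bound on $\Theta_k$ controls
$\Delta_{\xi_1}\cdots\Delta_{\xi_k}P_t^R\varphi$. By Assumption
\ref{a:global}, $P_t^R\varphi\to P_t\varphi$ pointwise. Let
$R\to\infty$ and take the supremum over $\varphi$. The measure-valued
function $\Gamma(x)=P_t(x,\cdot)$ then satisfies, for every $k$,
\begin{equation}\label{eq:differences}
  \|\Delta_{\xi_1}\cdots\Delta_{\xi_k}\Gamma(x)\|_\TV
  \le C_k\sup_{|y-x|\le\sum|\xi_i|}e^{kV(t,y)}\prod_{i=1}^k|\xi_i| .
\end{equation}
Since $\Delta_{2\xi}-2\Delta_\xi=\Delta_\xi^2$, the case $k=2$ shows
that $2^n\Delta_{2^{-n}\xi}\Gamma(x)$ converges. Its limit
$\Gamma'(x)\xi$ differs from $\Delta_\xi\Gamma(x)$ by $O(|\xi|^2)$. The
limit is additive in $\xi$ by the case $k=2$, and bounded by the case
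$k=1$. So it is the Fr\'echet derivative. The function $\Gamma'$
inherits \eqref{eq:differences}, with the order shifted by one. By
induction, $\Gamma$ is $C^\infty$ in total variation and
\eqref{eq:main} holds. For $T>1$ we use $P_T=P_1P_{T-1}$.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

Theorem \ref{th:cont} fails at the endpoint $\gamma=1$. In particular,
a purely qualitative bracket condition cannot replace
$\mathrm H(\gamma)$.

\begin{proposition}
Let $\HH=\ell^2$ with basis $e_1,e_2,\dots$. Take $Ae_j=20je_j$, $N=0$,
$d=1$ and $g_1=g=\sum_je^{-10j}e_j$. Then Assumptions
\ref{a:poly}--\ref{a:onesided} and $\mathrm H(1)$ hold, but $P_T$ is
not strong Feller for any $T>0$.
\end{proposition}

\begin{proof}
The three assumptions are immediate, and $A^ng\in\Bc_n$. Let
$I=\lfloor\lambda/20\rfloor$. For $j\le I$ consider the Lagrange
polynomial
\[
  \mathsf p_j(z)=\prod_{i\le2I,\ i\ne j}\frac{z-20i}{20(j-i)} .
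\]
Its degree is less than $\lambda$. The moduli of its coefficients have
sum at most $2I(2I+1)\binom{2I-1}{j-1}\le8^{2I}$. For $i>2I$,
\[
  |\mathsf p_j(20i)|\le2I\binom{i-1}{2I}\binom{2I-1}{j-1}\le8^i .
\]
Hence
$|e^{10j}\mathsf p_j(A)g-e_j|\le\sum_{i>2I}8^ie^{-5i}\le e^{-4I}$.
Therefore
\[
  |\Pi_\lambda\phi|\le\sqrt I\,\Bigl(8^{2I}e^{10I}
  \max_{n\le\lambda}|\ip{\phi}{A^ng}|+e^{-4I}|\phi|\Bigr),
\]
which gives $\mathrm H(1)$.

For $x=ce_1$ we have
$u(T)=ce^{-20T}e_1+\sum_je^{-10j}e_j\int_0^Te^{-20j(T-s)}dW(s)$. By the
Weierstrass theorem, the functions $e^{-20jt}$ with $j\ge2$ span a
dense subspace of $L^2(0,T)$. So there is a measurable function
$\Xi$, independent of $c$, such that almost surely
\[
  u_1(T)=ce^{-20T}+\Xi\bigl((u_j(T))_{j\ge2}\bigr).
\]
The graph of $\Xi$ has probability one under $P_T(0,\cdot)$, and
probability zero under $P_T(ce_1,\cdot)$ for every $c\ne0$.
\end{proof}

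\section{Non-adapted polynomials of Wiener processes}\label{sec:wiener}

The vector $\psi=\Pi K_{s,\tau}\phi$ in the proof of Theorem
\ref{th:malliavin} depends on the future of $W$. We deal with this by
proving a lower bound for all $\psi$ simultaneously.

Recall the words introduced in Section \ref{sec:proofs}, and that
$W_0(t)=t$. A \emph{chain of order $n$} is a family of processes $Y_w$,
$|w|\le n$, with values in a Euclidean space, such that $Y_w=0$ for
$|w|=n$ and
\[
  Y_w(t)=y_w+\sum_{k=0}^d\int_0^tY_{wk}\,dW_k\qquad\text{for }|w|<n ,
\]
where the $y_w$ are deterministic. For an interval $I$ we write
$\|Y\|_I^2=\sum_{i=1}^d\int_I|Y_i(t)|^2dt$.

We use two inequalities for polynomials. The first is Markov's: a
polynomial $\mathsf p$ of degree at most $n$ satisfies
$\sup_{[0,h]}|\mathsf p'|\le2n^2h^{-1}\sup_{[0,h]}|\mathsf p|$. By
duality, this holds for Hilbert-valued polynomials as well. The second
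is due to Carbery and Wright \cite[Theorem 8]{CW01}. There is an
absolute constant $c$ such that every nonzero polynomial $X$ of degree
at most $n$ in finitely many standard Gaussian variables satisfies
\begin{equation}\label{eq:CW}
  \PP\{|X|<\eps\,\E|X|\}\le cn\eps^{1/n}\qquad(\eps>0).
\end{equation}
By approximation in $L^2$, \eqref{eq:CW} extends to the sum of the
Wiener chaoses of order at most $n$. We put $c_0=\max\{4c,1\}$.

\begin{lemma}\label{l:trial}
Let $Y$ be a real-valued chain of order $n$, and let $\ell<n$ and
$h\in(0,1]$. If $\max_{|w|\le\ell}|y_w|\ge b>0$, then
$\PP\{\|Y\|_{[0,h]}<\theta\}\le1/2$, where
\begin{equation}\label{eq:theta}
  \theta=b\Bigl(\frac{h}{32n^3}\Bigr)^{\ell+1}(c_0n)^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
For a string $v$ in $\{0,\dots,d\}$, define iterated integrals by
$I_\emptyset=1$ and $I_{kv}(t,t')=\int_t^{t'}I_v(t,r)\,dW_k(r)$. Then
\[
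  Y_w(t+r)=\sum_{|wv|<n}Y_{wv}(t)I_v(t,t+r),
\]
and the integrals are independent of $\Fc_t$. By Brownian scaling and
the symmetry $W\mapsto-W$, each $\E[I_v(t,t+r)I_{v'}(t,t+r)]$ is a
monomial in $r$ of degree at most $|v|+|v'|$. It follows that:
\begin{itemize}
\item $r\mapsto\E[Y_w(t+r)\mid\Fc_t]$ is an $L^2(\Omega)$-valued
polynomial of degree at most $n$, with derivative $Y_{w0}(t)$ at $r=0$;
\item $r\mapsto\E|Y_w(t+r)-Y_w(t)|^2$ is a polynomial of degree at most
$2n$, with derivative $\sum_{k\ge1}\E Y_{wk}(t)^2$ at $r=0$.
\end{itemize}
Apply Markov's inequality to both on $[0,h/n]$. For every
$k\in\{0,\dots,d\}$ we get
\[
  \|Y_{wk}(t)\|_{L^2(\Omega)}\le\frac{6n^3}{h}
  \sup_{0\le r\le h/n}\|Y_w(t+r)\|_{L^2(\Omega)} .
\]
Take $w$ with $|w|\le\ell$ and $|y_w|\ge b$, and let $i$ be its first
letter. Using the last bound $|w|$ times, we find
\[
  \sup_{t\le h}\E Y_i(t)^2\ge b^2\Bigl(\frac{h}{6n^3}\Bigr)^{2\ell}.
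\]
The function $\E Y_i(t)^2$ is a polynomial of degree at most $2n$. By
Markov's inequality, it is at least half of its maximum on a
subinterval of length $h/(16n^2)$. Thus $X=\|Y\|_{[0,h]}^2$ satisfies
$\E X\ge b^2(h/(32n^3))^{2\ell+2}$. Since $X$ lies in the sum of the
chaoses of order at most $2n$, the lemma follows from \eqref{eq:CW}
with $\eps=(c_0n)^{-2n}$.
\end{proof}

Repeating this trial on $q$ consecutive intervals lowers the
probability to $2^{-q}$, while $\theta$ decreases only by the factor
$q^{-(\ell+1)}$. This leaves room for a union bound over $\psi$.

\begin{proposition}\label{p:wiener}
Let $Y$ be a chain of order $n$ in a space of dimension $M$, with
$|y_w|\le B$ for all $w$. Let $\ell<n$, $\delta\le1/(16d)$ and
$b,B'>0$, and let $q\ge1$ be an integer. Put $h=\delta/q$ and $t_j=jh$,
and define $\theta$ by \eqref{eq:theta}. Then, outside an event of
probability at most
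\begin{equation}\label{eq:badprob}
  8q(d+1)^{\ell+1}(B/B')^2+(1+8B'/\theta)^M\,2^{-q},
\end{equation}
every vector $\psi$ with $|\psi|\le2$ satisfies
\[
  \min_{0\le j<q}\max_{|w|\le\ell}|\ip{\psi}{Y_w(t_j)}|\ge2b
  \ \Longrightarrow\ \|\ip{\psi}{Y}\|_{[0,\delta]}\ge\theta/2 .
\]
\end{proposition}

\begin{proof}
Since $\delta+\sqrt{d\delta}\le1/2$, downward induction on $|w|$ gives
$\E|Y_w(t)|^2\le4B^2$ for $t\le\delta$. By Chebyshev's inequality,
\begin{equation}\label{eq:Ybounded}
  \|Y\|_{[0,\delta]}\le B',\qquad
  \max_{j<q}\max_{|w|\le\ell}|Y_w(t_j)|\le B'
\end{equation}
outside an event whose probability is bounded by the first term of
\eqref{eq:badprob}.

The ball $\{|\psi|\le2\}$ has a $\theta/(2B')$-net with at most
$(1+8B'/\theta)^M$ points. For $\psi'$ in the net, let
$\Omega_j(\psi')$ be the event that
\[
  \max_{|w|\le\ell}|\ip{\psi'}{Y_w(t_j)}|\ge b\qquad\text{and}\qquad
  \|\ip{\psi'}{Y}\|_{[t_j,t_{j+1}]}<\theta .
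\]
This event is $\Fc_{t_{j+1}}$-measurable. Conditionally on $\Fc_{t_j}$,
the processes $\ip{\psi'}{Y_w(t_j+\cdot)}$ form a real-valued chain. So
Lemma \ref{l:trial} gives $\PP(\Omega_j(\psi')\mid\Fc_{t_j})\le1/2$,
and $\bigcap_{j<q}\Omega_j(\psi')$ has probability at most $2^{-q}$.
Excluding these intersections for all $\psi'$ accounts for the second
term of \eqref{eq:badprob}.

Now let $\psi$ satisfy the premise, and let $\psi'$ be a nearest point
of the net. By \eqref{eq:Ybounded}, replacing $\psi$ by $\psi'$ changes
each quantity in the statement by at most $\theta/2\le b$. Hence the
first condition defining $\Omega_j(\psi')$ holds for every $j$. The
second must then fail for some $j$. Thus
$\|\ip{\psi'}{Y}\|_{[0,\delta]}\ge\theta$, and the conclusion follows.
\end{proof}

\section{Polynomial vector fields and Lie brackets}\label{sec:brackets}

It remains to bound the vector fields defined in \eqref{eq:Qw}.

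\begin{lemma}\label{l:brackets}
Under Assumption \ref{a:poly}, each $Q_w$ is a continuous polynomial
from $\HH_r$ to $\HH_{r'}$ whenever $0\le r'<r\le1$. There is a
constant $C_*>0$ such that \eqref{eq:Qbound} holds for all large
$\lambda$ and all $1\le n\le\lambda$.
\end{lemma}

\begin{proof}
Call an expression a \emph{tree} if it is built by composing the maps
$A,N_0,\dots,N_m$, its nodes, starting from copies of
$v,g_1,\dots,g_d$, its leaves. A tree with at most $n$ nodes has at
most $mn+1$ leaves.

Each operation in \eqref{eq:Qw} is a sum of terms of three kinds. One
replaces one or two leaves $v$ by some $g_k$. One replaces a leaf $v$
by a term of $F(v)$. The last inserts the tree into an argument of a
term of $F$. Hence, for $|w|\le n$, the vector $Q_w(v)$ is a linear
combination of at most $(Cn^2)^n$ trees with at most $n$ nodes each,
with coefficients of modulus at most one.

For $0<h\le r\le1$, each node is a multilinear map from $\HH_r$ to
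$\HH_{r-h}$ of norm at most $Ch^{-1/\sigma}$. This follows from
Assumption \ref{a:poly} and the bound
$\sup_{z\ge0}(1+z)e^{-hz^\sigma}\le Ch^{-1/\sigma}$. Evaluate a tree
starting from its leaves, and lose $h=(r-r')/n$ in the radius at each
node. This proves the first claim and gives
\[
  |Q_w(v)|_{r'}\le(Cn^2)^n
  \Bigl(\frac{Cn}{r-r'}\Bigr)^{n/\sigma}(C+|v|_r)^{mn+1}.
\]
Taking $r=1/\lambda$ and $r'=1/(2\lambda)$ gives \eqref{eq:Qbound}.
\end{proof}

\end{document}
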